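# Large-time resolution into shocks, rarefactions and contact waves for viscous hyperbolic systems without convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large-time behavior of every solution with small total variation of a strictly hyperbolic $n\times n$ system $u_t+A(u)u_x=u_{xx}$ whose characteristic fields are linearly degenerate or of finite type. The solution converges in the total variation norm to a finite superposition of viscous shocks, rarefactions and viscous contact waves. Up to shifts, these waves depend only on the two end states. All Riemann patterns are covered, including degenerate shocks attached to rarefactions of the same family. We assume no genuine nonlinearity, no entropy, no conservation form and no rate of spatial decay.

## 1. Introduction

Consider
$$u_t+A(u)u_x=u_{xx},\qquad u(0,\cdot)=u_0,\qquad u_0(\pm\infty)=u^\pm. \tag{1.1}$$
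Here $u\in\mathbb R^n$. The matrix $A$ is smooth near a state $u^*$, with eigenvalues $\lambda_1<\dots<\lambda_n$ and unit right eigenvectors $r_i$. Conservation laws are the case $A=Df$.

A basic expectation, going back to Gelfand [Ge] and Il'in–Oleinik [IO], is that $u$ approaches the viscous version of the Riemann solution with data $(u^-,u^+)$.

### 1.1 Previous results

*Scalar equations.* Non-convex fluxes have been treated by the maximum principle; see Weinberger [We], Gasnikov [Ga] and Henkin [He]. For the cubic flux, Huang, Wang and Zhang [HWZ1] used $a$-contraction to prove asymptotic stability of a degenerate shock attached to a weak rarefaction. Kang, Kwon and Shim [KKS] obtained uniform $L^2$ bounds for large perturbations of this pattern, for fluxes close to the cubic. Their paper is the starting point of this one.

*Systems: classical results.* Stability is known for weak Lax shocks [Go, Li2, SX, Fr], rarefactions [SZ], contact waves [LX], and certain superpositions of shocks and contact waves [Ze].

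*Systems: shocks together with rarefactions.* Kang, Vasseur and Wang treated the barotropic Navier–Stokes system [KVW1] and generic Riemann solutions of the Navier–Stokes–Fourier system [KVW2]. For general genuinely nonlinear systems with a convex entropy, Meng [Me] treated a 1-shock followed by an $n$-rarefaction or an $n$-shock. That argument needs the shocks to belong to extremal families; see [KMV]. For a non-convex system, Huang, Wang and Zhang [HWZ2] treated one shock and one rarefaction of different families, in viscoelasticity with stress $v-v^3$.

*General systems and general patterns.* The best result we know is that of Bianchini and Bressan [BB, §16]: for small BV data, $u(t,t\xi)$ converges to the Riemann solution in $L^1_{\rm loc}(d\xi)$. This gives no information on structures of width $o(t)$, such as shock layers, contact layers or persistent oscillations.

### 1.2 New results

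Put $\Gamma_i=r_i\cdot\nabla\lambda_i$. We assume:

**(H)** Each field is either *linearly degenerate*, meaning $\Gamma_i\equiv0$ near $u^*$, or of *finite type*, meaning $(r_i\cdot\nabla)^k\lambda_i(u^*)\neq0$ for some $k\ge1$.

Lax's classical hypothesis is the case $k=1$. Some condition like (H) is needed for the Riemann solution to consist of finitely many waves, even when $n=1$.

There are three kinds of elementary waves.

* A **viscous shock** of speed $\sigma$ is a nonconstant BV solution of $W''=(A(W)-\sigma)W'$. It may be sonic at one or both ends. Its variable is $y=x-X(t)$.
* A **rarefaction** is a continuous function $W$ that is constant on each side of an interval $[\xi^-,\xi^+]$. On that interval it follows an integral curve of $r_i$, with $\lambda_i(W(\xi))=\xi$. Its variable is $y=x/t$.
* A **viscous contact wave** is $W(y)=R\big(\int_{-\infty}^yP\big)$. Here $R$ is an integral curve of a linearly degenerate field, and $P$ has one sign, has Gaussian decay and solves (6.7). Its speed is the constant $\sigma=\lambda_i(R)$. Its variable is $y=(x-X(t))/\sqrt t$.

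**Theorem 1.** *Assume (H). There is $\delta>0$ such that, whenever $|u^--u^*|<\delta$ and $|u^+-u^-|<\delta$, there are finitely many elementary waves $W_1,\dots,W_N$ joining $u^-$ to $u^+$ in order of nondecreasing speed, with the following property.*

*Let $u$ solve (1.1) with $\operatorname{TV}(u_0)<\delta$. Then the shocks and contact waves admit $C^1$ shifts $X_\nu$, with $\dot X_\nu(t)\to\sigma_\nu$ and with mutual distances tending to infinity, such that*
$$\tilde u(t,x)=u^-+\sum_{\nu=1}^N\big(W_\nu(y_\nu)-W_\nu(-\infty)\big)$$
*satisfies*
$$\lim_{t\to\infty}\Big(\|u(t)-\tilde u(t)\|_{L^\infty}+\operatorname{TV}\big(u(t)-\tilde u(t)\big)\Big)=0 .$$

The first step of the proof needs only strict hyperbolicity.

**Theorem 2.** *Do not assume (H). If $|u^--u^*|$ and $\operatorname{TV}(u_0)$ are small enough, then for every $\Lambda>0$,*
$$\Big\|u_t+\frac xt\,u_x\Big\|_{(L^1\cap L^\infty)(\{|x|\le\Lambda t\})}\to0\qquad(t\to\infty).$$
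*Hence, if $t_k\to\infty$ and $x_k/t_k\to\sigma\in\mathbb R$, every limit of $u(t_k+\cdot,x_k+\cdot)$ is a constant or a travelling wave of speed $\sigma$.*

**Remarks.**

1. To our knowledge, Theorem 1 is the first asymptotic stability theorem for arbitrary Riemann patterns of general systems, even under Lax's hypothesis. It also appears to be the first for a non-convex system with a shock attached to a rarefaction of the same family. No relation between the wave strengths is required.
2. By scaling, Theorem 1 describes the inviscid limit for Riemann data in the BV norm, across the layers. In particular, the $W_\nu$ are the viscous versions of the waves in the vanishing viscosity Riemann solution of [BB].
3. The equation $u_t+(u^3)_x=u_{xx}$ is invariant under $u\mapsto a\,u(a^4t,a^2x)$. For this model of [HWZ1, KKS], Theorem 1 therefore holds for all BV data and all wave strengths.
4. We treat the identity viscosity matrix and BV data, and we obtain no rate. The theorem does not contain the cited results on physical viscosity or on $H^1$ perturbations.

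### 1.3 Method

We use the gradient decomposition of Bianchini and Bressan and the finiteness of its total source. In the inviscid theory, the principle that finite total interaction forces a noninteracting pattern is due to Liu [Li1].

The main new estimate (§3) is a time-dependent, anisotropic version of the length functional of [BB]. It shows that the waves located at $x$ travel with speed $x/t$. We then classify the limits of $u(t,\cdot)$ as curves parametrized by wave strength (§4). Finally we restore the spatial scale of each wave: $1$ for shocks, $t$ for rarefactions (§5), and $\sqrt t$ for contact waves (§6).

## 2. The Bianchini–Bressan decomposition

Write $\lambda_i^*=\lambda_i(u^-)$, and let $\|\cdot\|_p$ be the norm of $L^p(\mathbb R)$.

**Theorem BB** ([BB], Theorem 1 and §§4–6, 10). *There are $\delta_1>0$ and a smooth compactly supported $\theta:\mathbb R\to[-2\delta_1,2\delta_1]$ with $\theta(s)=s$ for $|s|\le\delta_1$. There are smooth unit vectors $\tilde r_i(u,v,\sigma)$ and smooth scalars $\tilde\lambda_i(u,v,\sigma)$, defined for $(u,v)\in\mathbb R^n\times\mathbb R$ near $(u^-,0)$ and $|\sigma-\lambda_i^*|\le2\delta_1$, such that*
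$$\begin{gathered}\tilde r_i(u,0,\sigma)=r_i(u),\qquad \tilde\lambda_i(u,0,\sigma)=\lambda_i(u),\\ (A(u)-\tilde\lambda_i)\tilde r_i=v\big(\tilde r_{i,u}\tilde r_i+(\tilde\lambda_i-\sigma)\tilde r_{i,v}\big).\end{gathered}\tag{2.1}$$
*For every small $\varepsilon>0$ there are $\delta>0$ and $t_0\ge1$ with the following property. If $\operatorname{TV}(u_0)<\delta$, then (1.1) has a unique global solution, and $u(t,\pm\infty)=u^\pm$. For $t\ge t_0$,*
$$u_x=\sum_i v_i\tilde r_i,\qquad u_t=\sum_i(w_i-\lambda_i^*v_i)\tilde r_i. \tag{2.2}$$
*Here $v_i,w_i$ are $C^{1,1}$ functions of $(u,u_x,u_{xx})$, and $\tilde r_i,\tilde\lambda_i$ are evaluated at $(u,v_i,\sigma_i)$, with $\sigma_i=\lambda_i^*-\theta(w_i/v_i)$. The $L^1$ and $L^\infty$ norms of $v_i,w_i,v_{i,x},w_{i,x}$ are at most $\varepsilon$. With $L_ih=h_t+(\tilde\lambda_ih)_x-h_{xx}$,*
$$L_iv_i=\phi_i,\qquad L_iw_i=\psi_i,\qquad \int_{t_0}^\infty\big(\|\phi_i\|_1+\|\psi_i\|_1\big)\,dt\le\varepsilon. \tag{2.3}$$
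*All constants are uniform for $u^-$ near $u^*$.*

Where $v_i=0$, the value of $\sigma_i$ is irrelevant. By (2.1), $\tilde r_{i,\sigma}$ and $\tilde\lambda_{i,\sigma}$ are $O(|v|)$, so the coefficient of $L_i$ is Lipschitz in $(t,x)$. By interior parabolic regularity, all derivatives of $u$ are bounded for $t\ge t_0$. Hence $v_i$ and $w_i$ have bounded second derivatives.

Fix $\kappa>0$ with $5\kappa\le\delta_1$ and $20\kappa\le\min_i(\lambda_{i+1}^*-\lambda_i^*)$. Constants $C$ do not depend on $\varepsilon$, which we decrease finitely many times. We may assume $|\tilde\lambda_i(u,v,\sigma)-\lambda_i^*|\le\kappa$ whenever $|u-u^-|\le n\varepsilon$ and $|v|\le\varepsilon$. Set
$$I_i(t)=\{x:\ |x/t-\lambda_i^*|\le4\kappa\}.$$
Differential inequalities are understood in distributions.

**Lemma 2.1.** *Let $i\ne j$.*

(a) *The limits $\ell_i=\lim_{t\to\infty}\|v_i(t)\|_1$ and $s_i=\lim_{t\to\infty}\int v_i\,dx$ exist.*

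(b) *The norms of $v_i(t)$ and $w_i(t)$ in $(L^1\cap L^\infty)(\mathbb R\setminus I_i(t))$ tend to $0$.*

(c) $\int_{t_0}^\infty\|v_iv_j\|_1\,dt\le C\varepsilon^2$.

(d) *As $T\to\infty$, $\int_T^\infty|v_j(t,Y(t))|\,dt\to0$, uniformly over $C^1$ curves with $Y(T)\in I_i(T)$ and $|\dot Y-\lambda_i^*|\le\kappa$.*

*Proof.* Kato's inequality $L_i|v_i|\le|\phi_i|$ gives, for weights $0\le\chi\le1$,
$$\frac d{dt}\int\chi|v_i|\le\int(\chi_t+\tilde\lambda_i\chi_x+\chi_{xx})|v_i|+\|\phi_i\|_1. \tag{2.4}$$
Taking $\chi=1$, and using $\frac d{dt}\int v_i=\int\phi_i$, proves (a).

For (b), take $\chi=h(x-(\lambda_i^*+2\kappa)t-a)$ with $h(x)=(1+e^{-\kappa x})^{-1}$. Since $h''\le\kappa h'$, the bracket in (2.4) is nonpositive. Thus
$$\limsup_{t\to\infty}\int_{x>(\lambda_i^*+4\kappa)t}|v_i|\le\int\chi(T)|v_i(T)|+\int_T^\infty\|\phi_i\|_1\,dt .$$
Let $a\to\infty$ and then $T\to\infty$. The other half-line and $w_i$ are handled in the same way. The $L^\infty$ statement follows from the Lipschitz bounds.

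Parts (c) and (d) use the transversal weight of [BB, §7]. Suppose $j>i$; the other case is symmetric. Let $K(x)=\min(1,e^{-\kappa x})$. Then $(\tilde\lambda_j(t,x)-\tilde\lambda_i(t,y))K'+2K''\le-2\kappa\delta_0$. Therefore
$$\frac d{dt}\iint K(x-y)|v_j(t,x)||v_i(t,y)|\,dx\,dy\le-2\kappa\|v_iv_j\|_1+\varepsilon(\|\phi_i\|_1+\|\phi_j\|_1),$$
which gives (c). Similarly, (2.4) for $v_j$ with $\chi=K(x-Y(t))$ gives
$$\kappa\int_T^\infty|v_j(t,Y(t))|\,dt\le\int K(x-Y(T))|v_j(T,x)|\,dx+\int_T^\infty\|\phi_j\|_1\,dt .$$
The right side tends to $0$ by (b). ∎

## 3. Waves at $x$ travel with speed $x/t$

Choose a smooth $\Xi_i$ with $\Xi_i(\xi)=\xi$ for $|\xi-\lambda_i^*|\le4\kappa$. We require $|\Xi_i-\lambda_i^*|\le5\kappa$, $0\le\Xi_i'\le1$, and that $\Xi_i'$ have compact support. Define
$$\xi_i=\Xi_i(x/t),\qquad z_i=w_i+(\xi_i-\lambda_i^*)v_i,$$
$$e_i=v_{i,x}-(\tilde\lambda_i-\xi_i)v_i-z_i,\qquad J_i=v_iz_{i,x}-z_iv_{i,x}.$$
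Since $\sigma_i-\xi_i=\theta(\lambda_i^*-\xi_i)-\theta(w_i/v_i)$ and $\theta$ is Lipschitz,
$$|(\sigma_i-\xi_i)v_i|\le C|z_i|. \tag{3.1}$$
Also $|v_i^2\sigma_{i,x}|\le C|v_iw_{i,x}-w_iv_{i,x}|\le C(|J_i|+v_i^2/t)$.

**Proposition 3.1.** $\|z_i(t)\|_1+\|e_i(t)\|_1\to0$ *as* $t\to\infty$.

*Proof. Step 1: a bound for $e_i$.* Differentiating (2.2) and using (2.1), we have
$$u_{xx}=\sum_i\big[v_{i,x}(\tilde r_i+v_i\tilde r_{i,v})+v_i\tilde r_{i,u}u_x+v_i\sigma_{i,x}\tilde r_{i,\sigma}\big],$$
$$Au_x=\sum_i\big[\tilde\lambda_iv_i\tilde r_i+v_i^2\tilde r_{i,u}\tilde r_i+v_i^2(\tilde\lambda_i-\sigma_i)\tilde r_{i,v}\big].$$
Inserting these in $u_t=u_{xx}-Au_x$ yields
$$\sum_ie_i(\tilde r_i+v_i\tilde r_{i,v})=-\sum_iv_i\big(z_i+(\sigma_i-\xi_i)v_i\big)\tilde r_{i,v}-\sum_iv_i\sigma_{i,x}\tilde r_{i,\sigma}-\sum_{i\ne j}v_iv_j\tilde r_{i,u}\tilde r_j .$$
The vectors on the left are close to the basis $r_i(u^-)$. Hence
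$$\|e_i\|_1\le C\sum_j\big(\varepsilon\|z_j\|_1+\|J_j\|_1\big)+C\sum_{j\ne k}\|v_jv_k\|_1+\frac Ct. \tag{3.2}$$

*Step 2: the equation for $z_i$.* We drop the index $i$. The product rule gives
$$L(\xi v)=\xi\phi+\frac{\Xi'}t\Big[\big(\tilde\lambda-\tfrac xt\big)v-v_x\Big]-\frac1t(\Xi'v)_x .$$
The square bracket equals $-z-e+(\xi-x/t)v$. Thus
$$Lz=\psi+(\xi-\lambda^*)\phi+\frac1t\big[-z-(\Xi'v)_x+E\big],\tag{3.3}$$
where $E=(1-\Xi')z-\Xi'e+\Xi'\cdot(\xi-x/t)v$. By Lemma 2.1(b), $\|E\|_1\le\|e\|_1+o(1)$.

*Step 3: the functional.* Fix $a\in(0,1)$ and put
$$\Phi=\sqrt{z^2+a^2v^2},\qquad D=\int\frac{a^2J^2}{\Phi^3}\,dx .$$
Quotients are set to zero where $\Phi=0$. The chain rule gives
$$\frac d{dt}\int\Phi+D\le\int\frac z\Phi\,Lz+\int\frac{a^2v}{\Phi}\,\phi .$$
To justify this at the zeros of $\Phi$, apply the chain rule to $\sqrt{\Phi^2+\gamma^2}-\gamma$. The additional term is bounded by $|\tilde\lambda_x|\min(\gamma,\Phi)$. Then let $\gamma\to0$ and use Fatou's lemma.

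We estimate the three terms in the bracket of (3.3). First,
$$z^2/\Phi\ge\Phi-a|v|.$$
Second, $(z/\Phi)_x=a^2vJ/\Phi^3$. We integrate by parts on each component of $\{\Phi>0\}$; the boundary terms vanish because $v$ does. This gives
$$\frac1t\Big|\int\frac z\Phi(\Xi'v)_x\Big|\le\frac1t\int\frac{a^2v^2|J|}{\Phi^3}\le\frac D2+\frac1{2t^2}\int\frac{a^2v^4}{\Phi^3}\le\frac D2+\frac{C}{at^2}.$$
Third, we bound $E$ by (3.2), and use
$$\frac Ct\|J\|_1\le\frac D2+\frac{C'}{a^2t^2}\int\Phi^3 .$$

Now sum over $i$ and set $\mathcal N=\sum_i\int\Phi_i$. For small $\varepsilon$, independent of $a$, the term $C\varepsilon\mathcal N/t$ is absorbed. We obtain
$$\mathcal N'+\frac{\mathcal N}{2t}\le\frac{Ca+o(1)}t+F_a(t),$$
where $F_a\in L^1(t_0,\infty)$ by (2.3) and Lemma 2.1(c). Multiplying by $\sqrt t$ and integrating gives $\limsup\mathcal N\le2Ca$. Since $a$ is arbitrary, $\|z_i\|_1\to0$.

Since $z_{i,xx}$ is bounded, interpolation gives $\|z_{i,x}\|_\infty\to0$. So $\|J_i\|_1\to0$. Now (3.2) and Lemma 2.1(b) give $\|e_i\|_1\to0$. ∎

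*Proof of Theorem 2.* We have
$$u_t+\frac xtu_x=\sum_i\Big(z_i+\big(\tfrac xt-\xi_i\big)v_i\Big)\tilde r_i.$$
Proposition 3.1 and Lemma 2.1(b) give convergence in $L^1$. The Lipschitz bounds then give convergence in $L^\infty$. ∎

## 4. The limit curves

From now on we assume (H). By Proposition 3.1, (3.1) and Lemma 2.1(b),
$$u_x=v_i\,\tilde r_i\big(u,v_i,\tfrac xt\big)+o(1),\qquad v_{i,x}=\Big(\tilde\lambda_i\big(u,v_i,\tfrac xt\big)-\tfrac xt\Big)v_i+o(1)\quad\text{in }L^1(I_i(t)). \tag{4.1}$$

### 4.1 Compactness

Fix $i$. On $I_i(t)$ let
$$\tau_t(x)=\int_{\min I_i(t)}^x|v_i(t,x')|\,dx',$$
and let $x_t(\tau)$ be its left-continuous inverse. The map $\tau_t$ pushes $|v_i|\,dx$ forward to Lebesgue measure on an interval whose length tends to $\ell_i$.

Integrate (4.1) and make this change of variables. Up to uniformly vanishing errors, $u$, $v_i$ and $\int_{-\infty}^xv_i$ become uniformly Lipschitz functions of $\tau_t(x)$. Their $\tau$-derivatives are $\operatorname{sgn}v_i$ multiplied by $\tilde r_i$, by $\tilde\lambda_i-x/t$ and by $1$, respectively. The functions $x_t(\tau)/t$ are bounded and nondecreasing.

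Apply the Arzelà–Ascoli and Helly theorems. Every sequence $t\to\infty$ has a subsequence along which $x_t/t$ converges to a nondecreasing function $\Sigma$ at its continuity points in $(0,\ell_i)$, and
$$\sup_{x\in I_i(t)}\Big(|u-U(\tau_t)|+|v_i-p(\tau_t)|+\Big|\int_{-\infty}^xv_i-S(\tau_t)\Big|\Big)\to0. \tag{4.2}$$
Here $U,p,S$ are Lipschitz on $[0,\ell_i]$ and are extended by constants.

The signs $\operatorname{sgn}v_i(t,x_t(\cdot))$ converge weakly-* to $S'$, and the factors they multiply converge boundedly a.e. Hence
$$\begin{gathered}U'=S'\,\tilde r_i(U,p,\Sigma),\qquad p'=S'\,\big(\tilde\lambda_i(U,p,\Sigma)-\Sigma\big),\qquad S'p=|p|,\\ p(0)=p(\ell_i)=S(0)=0,\qquad S(\ell_i)=s_i .\end{gathered}\tag{4.3}$$
We take the same subsequence for all $i$. By Lemma 2.1(b), the $n$ curves $U$ join end to end and lead from $u^-$ to $u^+$.

If $|p|\ge c>0$ on $[a,b]$, then $x_t(b)-x_t(a)$ stays bounded. So **$\Sigma$ is constant on each component of $\{p\neq0\}$**. On such a component $S'$ is a constant $\pm1$, and differentiating (4.3) gives
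$$p''=\Gamma_i(U)+c_0p+c_1p',\qquad |c_0|+|c_1|\le C. \tag{4.4}$$

### 4.2 Classification

**Lemma 4.1.** $|S'|=1$ *a.e. on* $[0,\ell_i]$.

*Proof.* Given $\gamma>0$, choose $T$ with $\int_T^\infty\|\phi_i\|_1<\gamma$. Choose $h_0\in C_c^\infty$ with finitely many sign changes and $\|v_i(T)-h_0\|_1<\gamma$. Solve $L_ih=0$ with $h(T)=h_0$. Then $\|v_i(t)-h(t)\|_1<2\gamma$ for $t\ge T$.

By Sturm's theorem [An], the number of sign changes of $h(t)$ does not increase. Thus $I_i(t)$ splits into a bounded number of intervals $Q$ with
$$\sum_Q\Big|\int_Qv_i\Big|\ge\int_{I_i(t)}|v_i|-4\gamma .$$
By (4.2), $\int_0^{\ell_i}|S'|\ge\ell_i-4\gamma$. Since $|S'|\le1$, the claim follows. ∎

**Lemma 4.2.** *If field $i$ is linearly degenerate, then $p\equiv0$ and $U=R(S)$, where $R$ is the integral curve of $r_i$ with $R(0)=U(0)$. If it is of finite type, then $S$ is monotone, so that $\ell_i=|s_i|$.*

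*Proof.* Suppose $\Gamma_i\equiv0$, and consider a component of $\{p\ne0\}$. It has length at most $\varepsilon$, and $p$ vanishes at its ends. By Rolle's theorem and (4.4), $\sup|p'|\le C\varepsilon\sup|p'|$ there, which is impossible. So $p\equiv0$, and (4.3) gives $U=R(S)$.

Now let the field be of finite type, and suppose $S$ is not monotone. After reversing the orientation of $r_i$ if necessary, there is an interval with $S(a)=S(b)=h_0$ and $S>h_0$ on $(a,b)$. For $h\ge h_0$ put
$$E_h=\{\tau\in(a,b):S(\tau)>h\},\qquad F(h)=\int_{E_h}|p|\,d\tau .$$
Let $(a',b')$ be a component of $E_h$. Since $S'p=|p|$, we have $p(a')\ge0\ge p(b')$.

Let $R$ be the integral curve of $r_i$ with $R(h)=U(a')$. By (2.1), (4.3) and Gronwall's lemma, $|U-R(S)|\le C\int_{a'}^{b'}|p|$ on $(a',b')$. Also $\int_{a'}^{b'}\lambda_i(R(S))S'=0$. Therefore
$$\Big|\int_{a'}^{b'}\tilde\lambda_i(U,p,\Sigma)S'\Big|\le C\int_{a'}^{b'}|p| .$$
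Integrate the equation for $p$ over $(a',b')$, and integrate the term $\Sigma S'$ by parts. We obtain
$$|p(a')|+|p(b')|+\int_{(a',b')}(S-h)\,d\Sigma\le C\int_{a'}^{b'}|p|. \tag{4.5}$$
All three terms on the left are nonnegative.

Every point of $(a,b)$ where $S=h$ and $p\ne0$ is an endpoint of a component of $E_h$. The area formula, Lemma 4.1 and (4.5) now give
$$F(h)=\int_h^\infty\sum_{\tau\in(a,b),\ S(\tau)=h'}|p(\tau)|\,dh'\le C\int_h^\infty F(h')\,dh' .$$
Since $F$ vanishes for large $h$, Gronwall's lemma gives $F\equiv0$. So $p=0$ on $(a,b)$.

Then (4.5) with $h=h_0$ shows that $\Sigma$ is constant on $(a,b)$. By (4.3), $U=R(S)$ and $\lambda_i(R(S))=\Sigma$ there. Thus $\lambda_i$ is constant on an arc of an integral curve of $r_i$. This contradicts finite type. ∎

The next lemma is a version of the contraction argument in [BB, §14].

**Lemma 4.3.** *The numbers $s_i$, the endpoints of the $n$ curves, and the triples $(U,p,\Sigma)$ of the finite type fields depend only on $(u^-,u^+)$.*

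*Proof.* For a finite type field with $s_i\neq0$, rescale $\tau$ to $[0,1]$ and put $q_i=p/s_i$. For the other fields, use $U_i(\tau)=R(s_i\tau)$, where $R(0)=U(0)$, together with $q_i=0$ and $\Sigma_i=\lambda_i(U(0))$. This does not change the endpoints. In all cases,
$$U_i'=s_i\tilde r_i(U_i,s_iq_i,\Sigma_i),\qquad q_i'=F_i'-\Sigma_i,\qquad F_i(\tau):=\int_0^\tau\tilde\lambda_i(U_i,s_iq_i,\Sigma_i).$$
Moreover $0\le q_i\le C$ and $q_i(0)=q_i(1)=0$.

The function $F_i-q_i$ is convex, and it is affine on each component of $\{q_i>0\}$. It is therefore the convex envelope of $F_i$. Its slope is
$$\Sigma_i(\tau)=\sup_{a<\tau}\,\inf_{b>\tau}\frac{F_i(b)-F_i(a)}{b-a}\qquad\text{for a.e. }\tau.$$

Let $\Delta$ denote differences between two such families, and put $\mathcal D=\sum_i(|\Delta s_i|+\|\Delta U_i\|_\infty)$. The last formula and $\tilde\lambda_{i,\sigma}=O(|v|)$ give
$$\|\Delta q_i\|_\infty+\|\Delta\Sigma_i\|_\infty\le3\|\Delta F_i'\|_\infty\le C\mathcal D+C\varepsilon\big(\|\Delta q_i\|_\infty+\|\Delta\Sigma_i\|_\infty\big).$$
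So the left side is at most $C\mathcal D$. It follows that
$$\Delta U_i'=r_i(u^-)\,\Delta s_i+O(\varepsilon\mathcal D).$$
Both families join $u^-$ to $u^+$, so $|\sum_ir_i(u^-)\Delta s_i|\le C\varepsilon\mathcal D$. This gives $|\Delta s_i|\le C\varepsilon\mathcal D$, and then $\|\Delta U_i\|_\infty\le C\varepsilon\mathcal D$. Hence $\mathcal D=0$. ∎

For finite type fields, the convergence in §4.1 therefore holds as $t\to\infty$, without passing to subsequences. Reversing $r_i$ changes the signs of $v_i$ and $w_i$, so **we now assume $s_i\ge0$**. For finite type fields this gives $S(\tau)=\tau$ and $p\ge0$.

**Lemma 4.4.** *For a finite type field, $\{p>0\}$ has finitely many components.*

*Proof.* Let $\tau\in(0,s_i)$ be a zero of $p$. The one-sided derivatives are $p'(\tau\pm)=\lambda_i(U(\tau))-\Sigma(\tau\pm)$. Since $p\ge0$ and $\Sigma$ is nondecreasing, both vanish.

Thus on a component $(a,b)$ with $0<a<b<s_i$, equation (4.4) has zero Cauchy data at both ends. On so short an interval, its Cauchy kernel is positive and comparable to $|\tau-\tau'|$. Since $p(b)=0$, the function $\Gamma_i(U)$ has a zero in $(a,b)$.

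Suppose that components accumulate at $\tau_*$, say from the right; the other case is symmetric. Let $R$ be the integral curve of $r_i$ with $R(\tau_*)=U(\tau_*)$. By finite type, there is $m\ge0$ with
$$|\Gamma_i(R(\tau_*+h))|\asymp h^m\qquad(h\downarrow0).$$
Let $M(h)=\max_{[\tau_*,\tau_*+h]}p$. On this interval $|U-R|\le ChM(h)$. Integrating (4.4) from the left end of each component gives
$$M(h)\le Ch^2\big(h^m+hM(h)\big).$$
Hence $M(h)=O(h^{m+2})$, and
$$\Gamma_i(U(\tau_*+h))=\Gamma_i(R(\tau_*+h))+O(h^{m+3})\ne0$$
for small $h>0$. This contradicts the previous paragraph. ∎

So $[0,s_i]$ is a finite union of *shock intervals*, the closures of the components of $\{p>0\}$, and *rarefaction intervals*, on which $p\equiv0$.

## 5. Shocks and rarefactions

In this section field $i$ is of finite type.

### 5.1 Shocks

Let $[a,b]$ be a shock interval, with midpoint $c$ and with $\Sigma=\sigma$ inside. By (4.3), $\sigma$ is an average of $\tilde\lambda_i$, so $|\sigma-\lambda_i^*|\le\kappa$.

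Solve $\tau'(y)=p(\tau(y))$ with $\tau(0)=c$. Since $p$ is Lipschitz, $\tau$ maps $\mathbb R$ onto $(a,b)$. The functions $W=U\circ\tau$ and $\pi=p\circ\tau$ satisfy
$$W'=\pi\,\tilde r_i(W,\pi,\sigma),\qquad \pi'=(\tilde\lambda_i(W,\pi,\sigma)-\sigma)\pi .$$
By (2.1), $W''=(A(W)-\sigma)W'$. So $W$ is a viscous shock, and $\operatorname{TV}(W)=b-a$.

Put $Y(t)=x_t(c)$. Then $Y/t\to\sigma$, and $(u,v_i)(t,Y)\to(W(0),\pi(0))$. By (4.1) and Gronwall's lemma, $(u,v_i)(t,Y+\cdot)\to(W,\pi)$ locally uniformly. Since the derivatives of $u$ are bounded, $u(t,Y+\cdot)\to W$ in $C^1_{\rm loc}$.

For large $t$ we have $v_i(t,Y)\ne0$, so $Y$ is continuous. The implicit function theorem then gives a $C^1$ function $X=Y+o(1)$ with
$$\langle W'(0),\,u(t,X(t))-W(0)\rangle=0.$$
Differentiating this relation and using Theorem 2 gives $\dot X\to\sigma$. We have shown that
$$u_x(t,X(t)+\cdot)\to W'\quad\text{in }L^1_{\rm loc}(\mathbb R). \tag{5.1}$$
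For each fixed $y$, $\tau_t(X(t)+y)\to\tau(y)\in(a,b)$. So distinct shocks move infinitely far apart, even when their speeds agree.

### 5.2 An identity

This subsection applies to every field. Write $v=v_i$, $\phi=\phi_i$ and $\mu=\lambda_i(u)$. By (2.1), there are smooth functions $\alpha,\beta$ of $(u,v,\sigma)$ with
$$\tilde\lambda_i=\lambda_i(u)+\beta v,\qquad \nabla\lambda_i\cdot\tilde r_i=\Gamma_i(u)+\alpha v .$$
Hence
$$\mu_x=\Gamma_i(u)v+\alpha v^2+g,\qquad |g|\le C\sum_{j\ne i}|v_j| .$$
By (2.3) and Lemma 2.1(c), the function $\omega(t)=\|gv\|_1+\|\phi\|_1$ satisfies $\int_{t_0}^\infty\omega\le C\varepsilon$.

Let $\eta=\eta(v)$ be $C^2$, and put $\zeta=v\eta'-\eta$. The equation $L_iv=\phi$ gives
$$\eta_t+(\mu\eta+\beta v^2\eta'-\eta_x)_x=-\eta''v_x^2+\beta\eta''v^2v_x-\mu_x\zeta+\eta'\phi. \tag{5.2}$$

### 5.3 Rarefactions

On a rarefaction interval $[a,b]$ we have $U'=r_i(U)$ and $\Sigma=\lambda_i(U)$. The derivative $\Sigma'=\Gamma_i(U)$ is nonnegative and has finitely many zeros. So $W=U\circ\Sigma^{-1}$ defines an absolutely continuous rarefaction on some $[\xi^-,\xi^+]$, with $\operatorname{TV}(W)=b-a$.

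By monotonicity, $\tau_t(t\xi)\to\Sigma^{-1}(\xi)$ locally uniformly in $(\xi^-,\xi^+)$. So (4.2) gives, locally uniformly in that interval,
$$u(t,t\xi)\to W(\xi),\qquad v(t,t\xi)\to0,\qquad \int_{-\infty}^{t\xi}v\,dx\to\Sigma^{-1}(\xi). \tag{5.3}$$
Let $\Omega=\{\xi\in(\xi^-,\xi^+):\Gamma_i(W(\xi))>0\}$. We claim that
$$t\,u_x(t,t\,\cdot)\to W'\quad\text{in }L^1_{\rm loc}(\Omega). \tag{5.4}$$

The proof is an integral form of Oleinik's one-sided estimate. Put $f=1/\Gamma_i(W)=(\Sigma^{-1})'$. Fix $\xi_0\in\Omega$ and numbers $K'>K>f(\xi_0)$. Let $H$ be convex and $C^2$, with $H=0$ on $(-\infty,K]$ and $H'=1$ on $[K',\infty)$.

Use (5.2) with $\eta=H(tv)/t$. The explicit dependence on $t$ adds $\zeta/t$ to the right side. We have
$$0\le\eta,\zeta\le|v|,\qquad \frac{v\zeta}K\ge\frac\eta t,\qquad -\eta''v_x^2+\beta\eta''v^2v_x\le C\eta''v^4\le\frac{C_H|v|}{t^2}.$$

Let $\chi\ge0$ be a smooth cutoff, equal to $1$ near $\xi_0$, with sufficiently small support. By (5.3), there is $c>0$ such that $\Gamma_i(u)+\alpha v\ge(1+c)/K$ on the support of $\chi(x/t)$, for large $t$. Also $v\ge K/t$ wherever $\zeta\ne0$. Hence on this support
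$$\Big(\frac1t-\mu_x\Big)\zeta\le-\frac{c\,v\zeta}K+|gv|\le-\frac ct\eta+|gv| .$$

Multiply (5.2) by $\chi(x/t)$ and integrate. The terms with derivatives of $\chi$ are $o(1/t)$, because $\mu-x/t$ and $v$ tend to zero uniformly on the support. We get
$$\frac d{dt}\int\chi\eta\,dx\le-\frac ct\int\chi\eta\,dx+\frac{o(1)}t+C\omega(t).$$
Thus $\int\chi\eta\,dx\to0$.

Put $f_t(\xi)=t\,v(t,t\xi)$. Since $H(q)\ge(q-K')_+$, we have $(f_t-K')_+\to0$ in $L^1$ near $\xi_0$. Here $K'$ may be arbitrarily close to $f(\xi_0)$. A covering argument then gives $(f_t-f)_+\to0$ in $L^1(Q)$ for each compact interval $Q\subset\Omega$.

By (5.3), $\int_Q(f_t-f)\to0$. Hence $f_t\to f$ in $L^1(Q)$. Together with (4.1), this proves (5.4).

## 6. Contact waves

Let field $i$ be linearly degenerate, and keep the notation of §5.2. By Lemmas 4.2 and 4.3, there is an integral curve $R$ of $r_i$, determined by $u^\pm$, such that
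$$\sup_{x\in I_i(t)}\Big|u-R\Big(\int_{-\infty}^xv\Big)\Big|+\|v\|_\infty\to0. \tag{6.1}$$
Let $\sigma$ be the constant value of $\lambda_i$ on $R$. Define the shift by
$$\dot X=\mu(t,X),\qquad X(t_0)=\lambda_i^*t_0 .$$
Then $|X/t-\lambda_i^*|\le\kappa$, and $\dot X\to\sigma$ by (6.1).

Put $\alpha_0(s)=\alpha(R(s),0,\sigma)$ and $\beta_0(s)=\beta(R(s),0,\sigma)$. For $V\in L^1\cap L^2$ with $\|V\|_1\le\varepsilon$, define
$$B[V](y)=\beta_0(S_V)V+\int_0^y\alpha_0(S_V)V^2\,dy',\qquad S_V(y)=\int_{-\infty}^yV .$$

### Step 1: scale-invariant bounds

For $k>0$ define $\eta_k$ by
$$\eta_k(0)=\eta_k'(0)=0,\qquad \eta_k''(v)=\tfrac12k^{1/2}(k+|v|)^{-3/2}.$$
Weights of this kind come from the theory of parabolic equations with $L^1$ data [BG]. We have $|\eta_k'|\le1$ and $0\le\zeta\le\min(|v|,2v^2\eta_k'')$. Since $\Gamma_i=0$, (5.2) gives
$$\frac d{dt}\int\eta_k(v)+\frac12\int\eta_k''v_x^2\le C\int\eta_k''v^4+\omega .$$

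Let $M=\|v(t)\|_\infty$. Since $s^3\eta_k''(s)$ increases for $s>0$, we have $\int\eta_k''v^4\le\varepsilon M^3\eta_k''(M)$.

If $M>0$, there is an interval on which $|v|$ passes from $M/2$ to $M$ while staying between these values. Its length is at most $2\varepsilon/M$. By Cauchy–Schwarz,
$$M^3\eta_k''(M)\le8\varepsilon\int\eta_k''v_x^2 .$$
For small $\varepsilon$ the quartic term is therefore absorbed:
$$\frac d{dt}\int\eta_k(v)+\frac14\int\eta_k''v_x^2\le\omega. \tag{6.2}$$
Integrate in time, and note that $M^3\eta_k''(M)\ge2^{-5/2}k^2$ when $M>k$. For every $k>0$,
$$\int_{t_0}^\infty\!\!\int\eta_k''v_x^2\le C\varepsilon,\qquad \big|\{t\ge t_0:\|v(t)\|_\infty>k\}\big|\le C\varepsilon^2k^{-2}. \tag{6.3}$$

### Step 2: rescaling

Define
$$V_T(t,y)=\sqrt T\,v\big(Tt,\,X(Tt)+\sqrt T\,y\big)$$
for $Tt\ge t_0$, and $V_T=0$ otherwise. Then
$$\partial_tV_T+\partial_y\big((B_T+G_T)V_T\big)-\partial_y^2V_T=m_T\quad\text{in }\mathcal D'(\mathbb R^2),\tag{6.4}$$
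where
$$B_T=\beta V_T+\int_0^y\alpha V_T^2\,dy',\qquad G_T=\sqrt T\int_X^{X+\sqrt Ty}g\,dx .$$
The measure $m_T$ is the image, under the rescaling, of the fixed finite measure $\phi\,dx\,dt+v(t_0,x)\,dx\,\delta_{t_0}$. So $|m_T|$ concentrates at the origin, and $m_T\to s_i\delta_{(0,0)}$.

We show that the other families disappear in the limit: for every $\rho>0$,
$$\iint_{|y|\le\rho}|G_TV_T|\,dy\,dt=\frac1{\sqrt T}\int_{t_0}^\infty\!\!\int_{|x-X|\le\rho\sqrt T}\Big|\int_X^xg\Big|\,|v|\,dx\,dt\to0. \tag{6.5}$$
Split the time integral on the right at $T_1=\rho\sqrt T/\kappa$.

The integral in $x$ is at most $\varepsilon\int_{I_i(t)}|g|+C\int_{\mathbb R\setminus I_i(t)}|v|$, which tends to $0$ as $t\to\infty$. So the times $t\le T_1$ contribute $o(T_1)/\sqrt T=o(1)$.

The times $t\ge T_1$ contribute at most
$$\frac\varepsilon{\sqrt T}\int_{|h|\le\rho\sqrt T}\int_{T_1}^\infty|g(t,X(t)+h)|\,dt\,dh .$$
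This is $o(1)$ by Lemma 2.1(d), because $X(T_1)+h\in I_i(T_1)$. This proves (6.5).

### Step 3: compactness

Fix $t_*>0$. The second bound in (6.3) is invariant under the rescaling, and $\|V_T(t)\|_1\le\varepsilon$. Hence $V_T$ is bounded in $(L^1\cap L^{5/2})((0,t_*)\times\mathbb R)$. Also $\|B_TV_T\|_1\le C\|V_T\|_2^2$, so $B_TV_T$ is bounded in $L^1$ on this strip.

Apply Kato's inequality to (6.4), with a cutoff equal to $0$ for $|y|\le\rho$ and to $1$ for $|y|\ge2\rho$. Using (6.5), we obtain the tightness bound
$$\limsup_{T\to\infty}\ \sup_{t\le t_*}\int_{|y|\ge2\rho}|V_T(t)|\,dy\le C(t_*)\,(\rho^{-1}+\rho^{-2}).$$

The first bound in (6.3), with $k=T^{-1/2}$, reads
$$\iint(1+|V_T|)^{-3/2}(\partial_yV_T)^2\,dy\,dt\le C.$$
So $\partial_yV_T$ is bounded in $L^1_{\rm loc}$. By (6.4), $\partial_tV_T$ is bounded in $L^1_tH^{-2}_y$, locally in $\{t>0\}$. The Aubin–Lions–Simon lemma [Si] gives compactness in $L^1_{\rm loc}(\{t>0\})$.

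With tightness and the $L^{5/2}$ bound, a subsequence converges to some $V$ in $(L^1\cap L^2)((0,t_*)\times\mathbb R)$, for every $t_*$. We may assume that it also converges a.e., and in $L^1_y$ for a.e. $t$.

By (3.1) and Proposition 3.1, $(\sigma_i-\sigma)V_T\to0$ in $L^1_{\rm loc}(\{t>0\})$. Combine this with (6.1). Along a further subsequence, $\alpha\to\alpha_0(S_V)$ and $\beta\to\beta_0(S_V)$ a.e. on $\{V\neq0\}$. Hence $B_TV_T\to B[V]V$ in $L^1$ on each strip.

The limit satisfies
$$\begin{gathered}V_t+(B[V]V)_y-V_{yy}=s_i\delta_{(0,0)},\qquad V=0\ \text{ for }t<0,\\ \|V(t)\|_1\le\varepsilon,\qquad \big|\{t:\|V(t)\|_\infty>k\}\big|\le C\varepsilon^2k^{-2}\quad\text{for all }k>0.\end{gathered}\tag{6.6}$$

### Step 4: uniqueness of the limit

Let $V$ and $\bar V$ satisfy (6.6). Put $Z=V-\bar V$ and $b(t)=\|V\|_2+\|\bar V\|_2$. The bounds in (6.6) give $\|b\|_{L^{4,\infty}}\le C\varepsilon$, where $L^{p,\infty}$ denotes weak $L^p$ in time. Since $|S_V-S_{\bar V}|\le\|Z\|_1$,
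$$h(t):=\big\|B[V]V-B[\bar V]\bar V\big\|_1\le C\big(b\|Z\|_2+b^2\|Z\|_1\big).$$
Duhamel's formula for the heat equation gives
$$\|Z(t)\|_1\le C\int_0^t\frac{h(t')\,dt'}{(t-t')^{1/2}},\qquad \|Z(t)\|_2\le C\int_0^t\frac{h(t')\,dt'}{(t-t')^{3/4}} .$$

On $(0,t_*)$, the quantity
$$\mathcal Z=\big\|\|Z\|_1\big\|_{L^{4,\infty}}+\big\|\|Z\|_2\big\|_{L^{2,\infty}}$$
is finite. Hölder's inequality for weak spaces gives $\|h\|_{L^{4/3,\infty}}\le C\varepsilon\mathcal Z$. By the Hardy–Littlewood–Sobolev inequality and real interpolation, the two fractional integrals map $L^{4/3,\infty}$ to $L^{4,\infty}$ and to $L^{2,\infty}$, respectively. Thus $\mathcal Z\le C\varepsilon\mathcal Z$, and $Z=0$.

So the whole family $V_T$ converges. Problem (6.6) is invariant under parabolic scaling, so
$$V(t,y)=t^{-1/2}P(y/\sqrt t),$$
with $P\in L^1\cap L^\infty$ and $\int P=s_i$. The profile $P$ depends only on $u^\pm$.

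The equation says that $P'-(B[P]-y/2)P$ is constant. Averaging over $[\rho,2\rho]$ and letting $\rho\to\infty$ shows that the constant is zero:
$$P'=\Big(B[P]-\frac y2\Big)P,\qquad \int_{\mathbb R}P=s_i. \tag{6.7}$$
Since $B[P]$ is bounded, there are two cases. If $s_i=0$, then $P\equiv0$ and there is no wave. Otherwise $P$ is smooth and positive, with Gaussian decay.

### Step 5: convergence at every time

Testing (6.4) up to time $1$ shows that $V_T(1)\to P$ in distributions. By the $L^1$ bound, the convergence also holds against $C_0(\mathbb R)$.

By (6.2) with $k=T^{-1/2}$,
$$\int\eta_1(V_T(1))\le\int\eta_1(V_T(t))+o(1),$$
uniformly for $\frac12\le t\le1$. Average over $t\in(1-\gamma,1)$, let $T\to\infty$, and then let $\gamma\to0$. This gives $\limsup\int\eta_1(V_T(1))\le\int\eta_1(P)$.

Since $\eta_1$ is convex and $\eta_1'(P)\in C_0(\mathbb R)$, it follows that
$$\int\Big[\eta_1(V_T(1))-\eta_1(P)-\eta_1'(P)\big(V_T(1)-P\big)\Big]dy\to0 .$$
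As $P$ is bounded, the integrand is at least $c\min(|V_T(1)-P|,|V_T(1)-P|^2)$. With tightness, we conclude that $V_T(1)\to P$ in $L^1(\mathbb R)$.

In particular $\ell_i=s_i$. The wave $W=R(S_P)$ has $\operatorname{TV}(W)=s_i$, and (4.1) and (6.1) give
$$\sqrt t\,u_x\big(t,X(t)+\sqrt t\,\cdot\big)\to W'\quad\text{in }L^1_{\rm loc}(\mathbb R). \tag{6.8}$$

*Remark.* Differentiating (2.1) at $v=0$ gives $(A-\lambda_i)\tilde r_{i,v}=R''+\beta_0R'$ and $\alpha_0=\nabla\lambda_i\cdot\tilde r_{i,v}$ along $R$. If $R$ is a straight line, then $\alpha_0=\beta_0=0$. In that case $P$ is a Gaussian and $W$ is the familiar error-function profile.

## 7. Proof of Theorem 1

Let $W_1,\dots,W_N$ be the waves constructed in §§5–6, ordered first by family and then by $\tau$. They join $u^-$ to $u^+$, and their speeds are nondecreasing. By Lemma 4.3 and Step 4 of §6, they depend only on $u^\pm$. They exist for every pair $u^\pm$ in the theorem, since the construction applies to step data. Extend the shifts in any $C^1$ way to all $t\ge0$.

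We have shown that $\ell_i=s_i$ for every field. Since the $\tilde r_i$ are unit vectors,
$$\limsup_{t\to\infty}\|u_x(t)\|_1\le\sum_i\ell_i=\sum_\nu\operatorname{TV}(W_\nu). \tag{7.1}$$

Fix $\gamma>0$. For each $\nu$ choose a compact set $Q_\nu$ with
$$\int_{Q_\nu}|W_\nu'|\ge\operatorname{TV}(W_\nu)-\gamma.$$
For a rarefaction, take $Q_\nu$ inside the set $\Omega$ of §5.3.

The sets $Q_\nu(t)=\{x:y_\nu(t,x)\in Q_\nu\}$ are disjoint for large $t$. Indeed, different families lie in different cones, distinct shocks separate, the fans have disjoint interiors, and no shock speed lies in the interior of a fan.

By (5.1), (5.4) and (6.8),
$$\int_{Q_\nu(t)}\big|u_x-\partial_x[W_\nu(y_\nu)]\big|\,dx\to0 .$$
By (7.1), the integral of $|u_x|$ outside $\bigcup_\nu Q_\nu(t)$ is then at most $N\gamma+o(1)$. Each wave has variation at most $\gamma$ outside its own set $Q_\nu(t)$. Therefore
$$\limsup_{t\to\infty}\|u_x(t)-\tilde u_x(t)\|_1\le2N\gamma .$$
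Since $\gamma$ is arbitrary, $\operatorname{TV}(u-\tilde u)\to0$. Both functions equal $u^-$ at $x=-\infty$, so the convergence is also uniform. ∎
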